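\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\ra}{\rightarrow}
\newcommand{\wa}{\widehat}
\newcommand{\sC}{{\it C*}-}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bU}{{\mathbb U}}
\newcommand{\ud}{{{\mathbb U}(d)}}
\newcommand{\sud}{{{\mathbb{SU}}(d)}}
\newcommand{\mC}{{\mathcal C}}
\newcommand{\mE}{{\mathcal E}}
\newcommand{\mF}{{\mathcal F}}
\newcommand{\mG}{{\mathcal G}}
\newcommand{\mO}{{\mathcal O}}
\newcommand{\mT}{{\mathcal T}}
\newcommand{\UE}{{\mathcal{UE}}}
\newcommand{\SUE}{{\mathcal{SUE}}}
\newcommand{\coe}{\mO_\mE}
\newcommand{\ii}{\iota,\iota}
\newcommand{\ers}{\mE^r,\mE^s}
\newcommand{\hrs}{H^r,H^s}
\newcommand{\rep}{{\bf rep}\,}
\newcommand{\vect}{{\bf vect}}
\newcommand{\hilb}{{\bf hilb}}
\newcommand{\pt}{{\bf pt}\,}
\newcommand{\aut}{{\bf aut}\,}
\newcommand{\iso}{{\bf iso}}
\newcommand{\st}{{\bf st}}
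\newcommand{\ev}{{\rm ev}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Tensor \sC categories with non-simple unit,\\compact groupoids\\and\\group duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Doplicher-Roberts duality to all symmetric tensor \sC categories with conjugates, with no restriction on the algebra $C(X)$ of the identity object and no local triviality. Each of them is the representation category of a $\bZ_2$-graded compact groupoid with enough representations, unique up to Morita equivalence. For a vector bundle $\mE \ra X$, we extend Vasselli's injective duality map to a Galois correspondence, and classify all \sC subalgebras of the Cuntz-Pimsner algebra $\coe$ that contain the invariants of the special unitaries. Finally, we determine the compact spaces $X$ over which embeddings into vector bundles are always unique, and the metrizable ones over which they always exist.

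\bigskip

\noindent {\em AMS Subj. Class.:} 46L05, 46M15, 22D35, 22A22.

\noindent {\em Keywords:} tensor \sC category; compact groupoid; group bundle; Cuntz-Pimsner algebra; Galois correspondence.
\end{abstract}

\section{Introduction.}

Let $H := \bC^d$, $d \geq 2$, and let $G$ be a closed subgroup of $\ud$. The spaces $(\hrs)_G$ of intertwiners between tensor powers of $H$ form a category $\wa G$, and generate the fixed-point algebra $\mO_G$ of the Cuntz algebra $\mO_d$. Doplicher and Roberts recovered $G$ from the inclusion $\mO_G \subseteq \mO_d$ (\cite{DR87}). They went on to prove that a symmetric tensor \sC category with conjugates is, up to a grading, the dual of a unique compact group, provided that its identity object satisfies $(\ii) = \bC$ (\cite{DR89}).

In \cite{Vas05}, Vasselli set out to extend this theory to the case $(\ii) = C(X)$. He replaced $H$ by a vector bundle $\mE \ra X$, and $\mO_d$ by the Cuntz-Pimsner algebra $\coe$. To a group $G$ of unitaries of $\mE$ he attached a category $\wa G$ and a bundle of groups $\mG \ra X$, the {\em spectral bundle}. His duality result says that, for fixed $\mE$, the map $\mG \mapsto \wa G$ is injective (\cite[Prop.4.8]{Vas05}). Three questions remain: which categories arise from bundles of groups, when two such categories are isomorphic, and what the dual object of an abstract category is.

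Later work gave partial answers. An abstract category is a bundle over $X$ whose fibres are duals of compact groups (\cite{Vas07,Zit07}), and Zito suggested a connection with a duality for compact groupoids (\cite[\S 6]{Zit07}). The {\em locally trivial} categories with fibre $\wa G$, $G \subseteq \sud$, are classified by $H^1(X,NG/G)$, where $NG$ is the normalizer. They embed into vector bundles when their class lifts to $H^1(X,NG)$, and are otherwise described by gerbes; there is also a Galois correspondence for group bundles with fibre $G$ (\cite{Vas07,Vas09}). Without local triviality, the Hilbert extensions of a single quasi-special endomorphism correspond to the sections of a bundle $\Omega_\rho \ra X$, which may have none (\cite[\S 6]{Vas09A}, see also \cite{Vas06}).

\bigskip

Here we answer the three questions in general. The main result (Thm.\ref{duality}) is the following.

\begin{quote}
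{\em Every symmetric tensor \sC category with conjugates, direct sums and subobjects is, up to a grading, the category of equivariant vector bundles over a compact $K$-space $Y$, where $K$ is a compact group and $Y/K$ is the spectrum of $(\ii)$. The groupoid $K \ltimes Y$ is unique up to Morita equivalence, and all tensor functors come from morphisms of groupoids.}
\end{quote}

The theorem of \cite{DR89} is used on each fibre, and is not reproved. The closest precursor of $Y$ is the space $\Omega_\rho$, which in turn goes back to \cite{DR89A}. The idea of regarding fibre functors as the points of a spectrum is taken from Baez, who treated semisimple categories (\cite{Bae97}); see also \cite[\S 8]{Hen15}, and \cite{OS05} for an algebraic analogue of our result. The reconstruction of a given proper groupoid from its representations {\em together with the forgetful functor} is studied in \cite{Tre09,Tre24}. In our situation no such functor is given, and the groupoids need not have Haar systems.

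The remaining sections have the following content.

\bigskip

In Section \ref{sec_dual} we prove a Stone-Weierstrass theorem for tensor categories (Prop.\ref{sw}) and an extension lemma for invariant sections (Lemma \ref{ext}). The duality theorem follows from these.

\bigskip

In Section \ref{sec_gal} we return to the setting of \cite{Vas05}. The closed group bundles in the unitary bundle of $\mE$ correspond bijectively to the symmetric subcategories that are stable under partial traces (Thm.\ref{galois}). We decide when two duals are isomorphic (Cor.\ref{isodual}), and identify the spectral bundles (Cor.\ref{spectral}). Moreover, {\em every} \sC subalgebra of $\coe$ containing the invariants of the special unitaries is the fixed-point algebra of a unique closed group bundle (Thm.\ref{inter}).

\bigskip

In Section \ref{sec_emb} we ask over which spaces $X$ the embedding theorem of Doplicher and Roberts survives, so that the dual objects can be taken to be group bundles over $X$. For categories with trivial grading the answers are:
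\begin{itemize}
\item embeddings into vector bundles always exist and are unique if and only if $X$ is extremally disconnected (Thm.\ref{unique});
\item for metrizable $X$, they always exist if and only if every continuous function on $X$ has local square roots. We also describe these spaces topologically; they have dimension at most one (Thm.\ref{exist}).
\end{itemize}
The second statement is false without metrizability (Ex.\ref{nonmet}), and we do not characterize the non-metrizable spaces over which embeddings always exist.

\section{Keywords.}
\label{key}

Compact spaces are Hausdorff, and vector bundles are Hermitian and of finite rank. We write $\vect(X)$ for the category of vector bundles over $X$, and $\hilb$ when $X$ is a point.

For brevity, {\em tensor category} will mean an essentially small symmetric tensor \sC category with conjugates, direct sums and subobjects (see \cite{Mug06}; the last two can always be adjoined). The arrows from $\rho$ to $\tau$ form the space $(\rho,\tau)$, and $\eps$ is the symmetry. A conjugate of $\rho$ is an object $\bar\rho$ with solutions $R \in (\iota,\bar\rho\rho)$, $\bar R \in (\iota,\rho\bar\rho)$ of the conjugate equations. A {\em tensor functor} is a symmetric monoidal linear $*$-functor with unitary constraints. An {\em isomorphism} of tensor functors is a unitary monoidal natural transformation. If $\Theta$ is an automorphism of the identity functor and $\Theta^2 = 1$, then
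\begin{equation}
\label{koszul}
\eps^\Theta(\rho,\tau) := \eps(\rho,\tau) \circ \tfrac12 \left( 1 + \Theta_\rho \otimes 1 + 1 \otimes \Theta_\tau - \Theta_\rho \otimes \Theta_\tau \right)
\end{equation}
is again a symmetry, and $(\eps^\Theta)^\Theta = \eps$.

\bigskip

A {\em compact groupoid} $\Gamma$ is a topological groupoid whose space of arrows and space of objects $Z$ are compact. {\em Source and range are not assumed to be open.} The isotropy group of $z$ is $\Gamma_z$. If source and range coincide, $\Gamma$ is a {\em compact group bundle} over $Z$. A {\em representation} is a vector bundle over $Z$ with a continuous unitary action of $\Gamma$. The representations form a tensor category $\rep\Gamma$, with $(\ii) = C(Z/\Gamma)$. We say that $\Gamma$ has {\em enough representations} if, for every $z$, they separate the elements of $\Gamma_z$. By the Peter-Weyl theorem, this holds for the groupoid $K \ltimes Y$ of an action of a compact group on a compact space; in that case we also write $\vect_K(Y)$ for the category of representations.

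A continuous homomorphism $q : \Gamma \ra \Gamma'$ induces a tensor functor $q^* : \rep\Gamma' \ra \rep\Gamma$. We call $q$ a {\em weak equivalence} if it is an equivalence of the underlying abstract groupoids; no local sections are required. Two compact groupoids are {\em Morita equivalent} if they receive weak equivalences from a third one. A {\em grading} of $\Gamma$ is a continuous natural automorphism $z \mapsto k(z) \in \Gamma_z$ of the identity, with $k^2 = 1$. Applying (\ref{koszul}) to the action of $k$ gives a tensor category ${\bf rep}(\Gamma,k)$. Homomorphisms and Morita equivalences of graded groupoids are required to preserve the gradings.

\begin{thm}[{Doplicher-Roberts, \cite[\S 6, \S 7]{DR89}; see also \cite{Mug06}}]
\label{dr}
A tensor category with $(\ii) = \bC$ is equivalent to ${\bf rep}(G,k)$, for a compact group $G$ with a grading $k$. For every compact group $G$, each tensor functor $\rep G \ra \hilb$ is isomorphic to the forgetful functor, whose automorphism group is $G$.
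\end{thm}

Let $\mT$ be a tensor category with $(\ii) = C(X)$. By symmetry, $f \otimes t = t \otimes f =: ft$ for every $f \in C(X)$ and every arrow $t$. For $x \in X$, we divide each $(\rho,\tau)$ by the closed span of the arrows $ft$ with $f(x) = 0$, and denote by $t_x$ the class of $t$. After adjoining subobjects we get the {\em fibre} $\mT_x$, a tensor category with $(\ii) = \bC$. As for any $C(X)$-algebra (\cite[Thm.2.3]{Nil96}, \cite[\S 2]{Vas07}):
\begin{itemize}
\item[(F1)] $x \mapsto \|t_x\|$ is upper semicontinuous, and $\|t\| = \sup_x \|t_x\|$.
\end{itemize}
A partition of unity then gives:
\begin{itemize}
\item[(F2)] if $M$ is a closed $C(X)$-submodule of $(\rho,\tau)$, or of a $C(X)$-algebra, and $t_x \in \{ m_x : m \in M \}$ for every $x$, then $t \in M$.
\end{itemize}

\bigskip

Let $\mE \ra X$ have rank $d \geq 2$, and let $(\ers)$ be the space of bundle maps between its tensor powers. The Cuntz-Pimsner algebra $\coe$ is the closed span of these spaces, with $t$ and $t \otimes 1$ identified. It carries the endomorphism $\sigma(t) = 1 \otimes t$, and
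\begin{equation}
\label{intw}
t \, \sigma^r(a) = \sigma^s(a) \, t \ , \qquad t \in (\ers) \ , \ a \in \coe \ .
\end{equation}
A chart of $\mE$ over a closed set $U$ identifies the restriction of $\coe$ with $C(U,\mO_d)$. We denote by $\UE \ra X$ and $\SUE \ra X$ the bundles of unitary and special unitary operators of the fibres of $\mE$. Each $u \in \UE_x$ gives an automorphism $\wa u$ of the fibre $(\coe)_x \simeq \mO_d$, with $\wa u(t_x) = u^{\otimes s} t_x u^{*\otimes r}$ for $t \in (\ers)$. See \cite[\S 2, \S 4]{Vas05}.

\bigskip

The following topological results are needed only in \S \ref{sec_emb}. Sections are always continuous. A compact space is {\em extremally disconnected} if its open sets have open closures; every continuous surjection from a compact space onto such a space has a section (\cite{Gle58}). If a compact Lie group $L$ acts on a locally compact Hausdorff space $S$, then each $y \in S$ lies in a {\em slice}: a locally compact $L_y$-invariant subset $S_y$ such that $S_y/L_y \ra S/L$ is an open embedding (\cite[II.4, II.5]{Bre72}).

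A {\em continuum} is a compact connected metric space, and a {\em circle} is a space homeomorphic to $S^1$. A {\em convergence continuum} in a metric space is a continuum with more than one point which is the Hausdorff limit of continua disjoint from it. For compact metric spaces we use these facts (\cite[Ch.IV, V, VIII, X]{Nad92}).
\begin{itemize}
\item[(C1)] The subcontinua form a compact set for the Hausdorff metric. If no component meets both of two given closed sets, then some clopen set contains the first and misses the second.
\item[(C2)] A continuum without convergence continua is locally connected.
\item[(C3)] In a locally connected continuum without circles, any two points are separated by a third point.
\item[(C4)] A continuum with a base of open sets with finite boundary is arcwise connected.
\end{itemize}

\section{Tensor Categories and Compact Groupoids.}
\label{sec_dual}

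In this section $\mT$ is a tensor category with $(\ii) = C(X)$. By Thm.\ref{dr}, there are equivalences $\mT_x \simeq {\bf rep}(G_x,k_x)$, $x \in X$.

\subsection{The points of a tensor category.}

We first dispose of the grading.

\begin{lem}
\label{twist}
There is a unique automorphism $\Theta$ of the identity functor of $\mT$ that acts as $k_x$ on each fibre. It satisfies $\Theta^2 = 1$, and is preserved by tensor functors. For ${\bf rep}(\Gamma,k)$ it is the action of $k$.
\end{lem}

\begin{proof}
Given $\rho$ and a conjugate, consider the self-adjoint arrow
\[
\kappa := (R^* \otimes 1_\rho) \circ (1_{\bar\rho} \otimes \eps(\rho,\rho)) \circ (R \otimes 1_\rho) \in (\rho,\rho) \ .
\]
In ${\bf rep}(G_x,k_x)$ we can write $R_x = \sum_i e_i \otimes v_i$, with $\{e_i\}$ a homogeneous orthonormal basis of $\bar\rho$ and $\{v_i\}$ a homogeneous basis of $\rho$. Then $\kappa_x v = k_x \sum_i \langle v_i,v \rangle v_i$, so $\kappa_x$ is invertible with phase $k_x$. Every irreducible representation of $(\rho,\rho)$ factors through a fibre, hence $\kappa$ is invertible. Its phase $\Theta_\rho := \kappa|\kappa|^{-1}$ acts as $k_x$ on each fibre. By (F1), it is determined by this property, natural, multiplicative and involutive. The last two assertions follow from the formula for $\kappa$.
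\end{proof}

We call $\mT$ {\em even} if $\Theta = 1$. Every $\mT$ becomes even when $\eps$ is replaced by $\eps^\Theta$; we denote the result by $\mT^+$.

\begin{defn}
A {\bf point} of an even tensor category $\mT$ is a tensor functor $\omega : \mT \ra \hilb$. It {\bf lies over} $x \in X$ if $\omega(f) = f(x)$, $f \in C(X)$. The points and their isomorphisms form an abstract groupoid $\pt\mT$.
\end{defn}

The automorphism group $\aut\omega$ is compact, being closed in the product of the unitary groups of the spaces $\omega(\rho)$.

\begin{lem}
\label{points}
Let $\mT$ be even.
\begin{enumerate}
\item There is a point over each $x \in X$. Two points are isomorphic if and only if they lie over the same $x$.
\item If $\omega$ lies over $x$, then $\|\omega(t)\| = \|t_x\|$, and $\omega$ maps $(\rho,\tau)$ onto the space of $\aut\omega$-equivariant operators from $\omega(\rho)$ to $\omega(\tau)$.
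\item Every representation of $\aut\omega$ is contained in some $\omega(\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
A point restricts to a character of $C(X)$, so it lies over a unique $x$, which depends only on its isomorphism class. It is contractive and annihilates $ft$ when $f(x) = 0$, so it factors through $t \mapsto t_x$. Tensor functors and their isomorphisms extend to subobjects. Thus the groupoid of points over $x$ is equivalent to the groupoid of points of $\mT_x \simeq \rep G_x$, and everything follows from Thm.\ref{dr}.
\end{proof}

\begin{prop}
\label{sw}
A tensor functor $F : \mT \ra \mT'$ between even tensor categories is an equivalence if and only if $\omega \mapsto \omega F$ is an equivalence $\pt\mT' \ra \pt\mT$.
\end{prop}

\begin{proof}
Only sufficiency needs a proof. Let $X'$ be the spectrum of the algebra $(\ii)$ of $\mT'$. By Lemma \ref{points}(1), the continuous map $X' \ra X$ induced by $F$ is bijective, and we identify the two spaces. By Lemma \ref{points}(2) and (F1), $F$ is isometric. If $\omega$ is a point of $\mT'$ over $x$, then $\aut\omega \ra \aut(\omega F)$ is a continuous bijection, hence an isomorphism of compact groups.

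Let $t' \in (F\rho,F\tau)$. The operator $\omega(t')$ is equivariant, so it equals $\omega F(t)$ for some $t \in (\rho,\tau)$; that is, $t'_x = (Ft)_x$. Since the image of $(\rho,\tau)$ is a closed $C(X)$-submodule, (F2) shows that $F$ is full.

Let $\tau'$ be an object of $\mT'$. By Lemma \ref{points}(3), there is an equivariant isometry $\omega(\tau') \ra \omega F(\rho)$ for some $\rho$. We lift it to $v \in (\tau',F\rho)$. By (F1), $(v^*v)_y \geq 1/2$ for $y$ near $x$. We cover $X$ by finitely many such neighbourhoods, with arrows $v_i \in (\tau',F\rho_i)$, and form the column $w := (v_i) \in (\tau',F(\oplus_i \rho_i))$. Then $w^*w \geq 1/2$, so $w(w^*w)^{-1/2}$ is an isometry. Its range projection is the image under $F$ of a projection of $\mT$. The corresponding subobject is mapped by $F$ to an object unitarily equivalent to $\tau'$.
\end{proof}

Let $Z$ be a compact space and $I,I' : \mT \ra \vect(Z)$ tensor functors. Evaluation at $z \in Z$ gives points $I_z$, $I'_z$, and we set
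\begin{equation}
\label{defiso}
\iso(I,I') := \left\{ (z,u) \ : \ z \in Z \ , \ u : I_z \ra I'_z \mbox{ an isomorphism} \right\} \ .
\end{equation}
This is a closed subset of the fibred product over $Z$ of the bundles of unitaries from $I\rho$ to $I'\rho$, where $\rho$ runs over a small model of $\mT$. Hence it is compact. Its sections over $Z$ are exactly the isomorphisms from $I$ to $I'$.

\subsection{Representations of compact groupoids.}

Let $\Gamma$ be a compact groupoid with space of objects $Z$. Averaging over $\Gamma$ need not preserve continuity. We get around this by applying the Tietze-Gleason argument (\cite[I.2]{Bre72}) to a quotient of the frame bundle, where one averages over $\ud$ instead.

\begin{lem}
\label{ext}
Let $\mE$ be a representation of $\Gamma$. Every $\Gamma_z$-invariant vector $v \in \mE_z$ is the value at $z$ of a $\Gamma$-invariant section of $\mE$.
\end{lem}

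\begin{proof}
The rank of $\mE$ is locally constant and invariant, so we may assume that it is a constant $d$. Let $P\mE$ be the compact space of unitaries $p : \bC^d \ra \mE_{z'}$, $z' \in Z$. It carries commuting actions of $\Gamma$ on the left and $\ud$ on the right. The orbit relation of $\Gamma$ is a continuous image of the compact space $\Gamma \times_Z P\mE$, hence closed. Therefore $Q := \Gamma \backslash P\mE$ is compact Hausdorff.

The map $p \mapsto p^*v$ on the fibre $P\mE_z$ is $\Gamma_z$-invariant, so it descends to a continuous map on the image of this fibre, a closed subset of $Q$. By the Tietze theorem it extends to a continuous map $h : Q \ra \bC^d$. We put
\[
\psi(z') := \int_\ud p u \, h([pu]) \, du \ , \qquad p \in P\mE_{z'} \ .
\]
The integral does not depend on the choice of $p$ in the fibre. It defines a continuous $\Gamma$-invariant section, and $\psi(z) = v$.
\end{proof}

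Each $z \in Z$ gives a point $\ev_z : \mE \mapsto \mE_z$ of $\rep\Gamma$, and each arrow gives an isomorphism of points.

\begin{prop}
\label{tannaka}
The functor $\ev : \Gamma \ra \pt\rep\Gamma$ is full and essentially surjective. It is an equivalence if and only if $\Gamma$ has enough representations.
\end{prop}

\begin{proof}
The point $\ev_z$ lies over the orbit of $z$. By Lemma \ref{points}(1), $\ev$ is essentially surjective, and $\ev_z \simeq \ev_{z'}$ only if $z,z'$ are joined by an arrow. For fullness it remains to show that the image $L$ of $\Gamma_z$ in $A := \aut\ev_z$ is all of $A$. By Lemma \ref{ext}, an $L$-invariant vector of $\mE_z$ comes from $(\iota,\mE)$, and so it is $A$-invariant. By Lemma \ref{points}(3), $L$ and $A$ then have the same invariant vectors in every representation of $A$. As $L$ is closed, the Peter-Weyl theorem gives $C(A/L) = \bC$, so $L = A$. Finally, $\ev$ is faithful precisely when there are enough representations.
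\end{proof}

Combining this with Prop.\ref{sw}, we obtain:

\begin{cor}
\label{weak}
Let $q : \Gamma \ra \Gamma'$ be a continuous homomorphism of compact groupoids with enough representations. Then $q^*$ is an equivalence if and only if $q$ is a weak equivalence.
\end{cor}

\subsection{The duality theorem.}

Let $\rho$ be an object of an even tensor category. Its {\em rank} is $d_\rho := \bar R^* \circ \eps(\bar\rho,\rho) \circ R \in C(X)$. Applying a point $\omega$ over $x$ we find $d_\rho(x) = \dim\omega(\rho)$, so the rank is locally constant. We say that $\rho$ {\em generates} the category if every object is a subobject of a direct sum of tensor products of copies of $\rho$ and $\bar\rho$.

\begin{thm}
\label{duality}
Let $\mT$ be a tensor category with $(\ii) = C(X)$, and let $(\Gamma,k)$, $(\Gamma',k')$ be graded compact groupoids with enough representations.
\begin{enumerate}
\item There are a product $K$ of unitary groups, a compact $K$-space $Y$ with $Y/K = X$, a grading $k_0$, and a $C(X)$-linear equivalence
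\[ \mT \simeq {\bf rep}(K \ltimes Y,k_0) \ . \]
If $\mT$ is even, then $k_0$ is trivial and $\mT \simeq \vect_K(Y)$. If moreover $\mT$ is generated by an object of constant rank $d$, one can take $K = \ud$.
\item For every tensor functor $F : {\bf rep}(\Gamma',k') \ra {\bf rep}(\Gamma,k)$ there are continuous homomorphisms of graded compact groupoids
\[ \Gamma \stackrel{p}{\longleftarrow} \Gamma'' \stackrel{q}{\longrightarrow} \Gamma' \ , \]
with $p$ a weak equivalence, such that $p^*F \simeq q^*$. The two categories are equivalent if and only if $(\Gamma,k)$ and $(\Gamma',k')$ are Morita equivalent.
\item For continuous homomorphisms $q_1,q_2 : (\Gamma,k) \ra (\Gamma',k')$, every isomorphism $q_1^* \ra q_2^*$ is induced by a unique continuous natural transformation $q_1 \ra q_2$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with the case in which $\mT$ is even and $k,k'$ are trivial.

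(1) We may assume $\mT$ small and strict. Let $\mT_0$ be the full subcategory of objects of constant rank. It contains $\iota$ and is stable under tensor products. Any object acquires constant rank when we add suitable subobjects of $\iota$, given by clopen subsets of $X$. So every object is a subobject of an object of $\mT_0$. Consequently, tensor functors from $\mT_0$ into a tensor category extend to $\mT$, and their isomorphisms extend uniquely.

Let $Y$ be the set of tensor functors $\omega : \mT_0 \ra \hilb$ with $\omega(\rho) = \bC^{d_\rho}$ for all $\rho$. Such a functor consists of matrices $\omega(t)$, of norm at most $\|t\|$, and of unitary constraints
\[
J_{\rho,\tau} : \bC^{d_\rho} \otimes \bC^{d_\tau} \ra \bC^{d_{\rho\tau}} \ , \qquad J_0 : \bC \ra \bC^{d_\iota} \ .
\]
Each axiom is a continuous equation in finitely many of these data. Thus $Y$ is closed in a product of compact sets of matrices. The group $K := \prod_{\rho \in \mT_0} \bU(d_\rho)$ acts continuously on $Y$ by
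\[
\omega(t) \mapsto g_\tau \omega(t) g_\rho^* \ , \qquad
J_{\rho,\tau} \mapsto g_{\rho\tau} J_{\rho,\tau} (g_\rho \otimes g_\tau)^* \ , \qquad
J_0 \mapsto g_\iota J_0 \ ,
\]
where $t \in (\rho,\tau)$. The equality $g\omega = \omega'$ says exactly that $g$ is an isomorphism from $\omega$ to $\omega'$. By choosing orthonormal bases, we see that the restriction of any point of $\mT$ is isomorphic to an element of $Y$. Hence $K \ltimes Y \ra \pt\mT$ is an equivalence.

Define $F : \mT_0 \ra \vect_K(Y)$ as follows. The bundle $F(\rho)$ is $Y \times \bC^{d_\rho}$, with the diagonal action. Over $\omega \in Y$, the arrow $F(t)$ and the constraints of $F$ are those of $\omega$. This is a tensor functor, and we extend it to $\mT$. The composition
\[
K \ltimes Y \stackrel{\ev}{\longrightarrow} \pt\vect_K(Y) \longrightarrow \pt\mT
\]
is the equivalence just found, and $\ev$ is an equivalence by Prop.\ref{tannaka}. By Prop.\ref{sw}, $F$ is an equivalence. In particular it identifies $C(X)$ with $C(Y/K)$.

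Suppose that $\rho$ generates $\mT$ and has constant rank $d$. An automorphism of a point is determined by its component at $\rho$, so $K' := \prod_{\tau \neq \rho} \bU(d_\tau)$ acts freely on $Y$. Therefore $K \ltimes Y \ra \ud \ltimes (Y/K')$ is a weak equivalence, and Cor.\ref{weak} applies.

(2) Let $Z$, $Z'$ be the spaces of objects. Let $W$ be the set of triples $(z,z',u)$, with $z \in Z$, $z' \in Z'$ and $u : \ev_z F \ra \ev_{z'}$ an isomorphism. It is a compact space of the form (\ref{defiso}) over $Z \times Z'$. We define $\Gamma''$ to have space of objects $W$; the arrows from $(z_1,z'_1,u_1)$ to $(z_2,z'_2,u_2)$ are the pairs $\gamma : z_1 \ra z_2$, $\gamma' : z'_1 \ra z'_2$ such that $u_2 \gamma = \gamma' u_1$. They form a closed subset of $W \times W \times \Gamma \times \Gamma'$, so $\Gamma''$ is a compact groupoid. Let $p,q$ be the projections. The components $u$ give an isomorphism $p^*F \simeq q^*$.

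By Prop.\ref{tannaka} for $\Gamma'$, the map $W \ra Z$ is surjective, and $\gamma$, $u_1$, $u_2$ determine exactly one $\gamma'$. Thus $p$ is a weak equivalence. Pulling back along $p$, we see that $\Gamma''$ has enough representations. By Cor.\ref{weak}, $p^*$ is an equivalence, and $F$ is an equivalence if and only if $q$ is a weak equivalence. The same corollary shows that Morita equivalent groupoids have equivalent categories.

(3) By Prop.\ref{tannaka}, the value of the given isomorphism at $z$ is the action of a unique arrow $\eta(z) : q_1(z) \ra q_2(z)$, and $\eta$ is natural. The graph of $\eta$ is closed in $Z \times \Gamma'$, so $\eta$ is continuous.

We now allow gradings. By (1), $\mT^+ \simeq \vect_K(Y)$. By (3), $\Theta$ is the action of a grading $k_0$ of $K \ltimes Y$, whence $\mT \simeq {\bf rep}(K \ltimes Y,k_0)$. By Lemma \ref{twist}, a tensor functor ${\bf rep}(\Gamma',k') \ra {\bf rep}(\Gamma,k)$ is the same as a tensor functor $\rep\Gamma' \ra \rep\Gamma$ carrying the action of $k'$ to that of $k$. For such a functor, $(z,z',u) \mapsto (k(z),k'(z'))$ is a grading of $\Gamma''$, preserved by $p$ and $q$. This gives (2). Statement (3) does not involve the symmetry.
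\end{proof}

\begin{rem}
Uniqueness requires enough representations. Consider the bundle of $2$-tori over $S^1$ whose monodromy is a hyperbolic automorphism. The weights of a representation form a finite set invariant under the monodromy, so they are trivial. This groupoid therefore has the same representations as the space $S^1$.
\end{rem}

\section{The Galois Correspondence of a Vector Bundle.}
\label{sec_gal}

We fix a vector bundle $\mE \ra X$ of rank $d \geq 2$ over a compact space. When working on a single fibre, we identify it with $H = \bC^d$.

A {\em closed group bundle} is a closed set $\mG \subseteq \UE$ whose fibres $\mG_x$ are subgroups. It is a compact groupoid, with $\mE$ as a representation. Its {\em dual} $\wa\mG$ is the category with objects $\mE^r$, $r \geq 0$, and with arrows the spaces $(\ers)_\mG$ of equivariant maps. For any set $S \subseteq \coe$ we define the stabilizer
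\[
\st(S) := \bigcup_{x \in X} \left\{ u \in \UE_x \ : \ \wa u(t_x) = t_x \ , \ t \in S \right\} \ .
\]
Local charts show that $u \mapsto \| \wa u(t_x) - t_x \|$ is continuous on $\UE$, so $\st(S)$ is a closed group bundle.

\subsection{Subcategories.}

Let $\theta \in (\mE^2,\mE^2)$ be the flip. The {\em partial trace} $\Tr : (\mE^{r+1},\mE^{s+1}) \ra (\ers)$ is given by $\Tr(a \otimes b) := {\rm tr}(b) a$, where $b \in (\mE,\mE)$.

\begin{defn}
An {\bf admissible category} over $\mE$ is a family $\mC$ of closed subspaces $\mC(r,s) \subseteq (\ers)$ which contains $C(X)$, the identities and $\theta$, and is stable under composition, adjoints, tensor products and partial traces.
\end{defn}

\begin{thm}
\label{galois}
The map $\mG \mapsto \wa\mG$ is an order-reversing bijection from the closed group bundles in $\UE$ onto the admissible categories over $\mE$. Its inverse is $\mC \mapsto \st(\mC)$. Evaluation at $x$ maps $(\ers)_\mG$ onto $(\hrs)_{\mG_x}$.
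\end{thm}

\begin{proof}
Clearly $\wa\mG$ is admissible, and the last assertion is Lemma \ref{ext} for $\mE^s \otimes \bar\mE^r$. A closed subgroup of $\ud$ is the stabilizer of its invariants in the spaces $H^s \otimes \bar H^r$, because the coefficients of these representations span a dense subspace of $C(\ud)$. Hence $\st(\wa\mG) = \mG$.

Let $\mC$ be admissible and $\mG := \st(\mC)$. Fix $x$, and let $\mC_x(r,s) \subseteq H^s \otimes \bar H^r$ be the space of values of $\mC(r,s)$ at $x$. If $v,w$ are tensor words in $H$ and $\bar H$, a reordering of factors identifies $(v,w) = w \otimes \bar v$ with some $H^s \otimes \bar H^r$. Let $\mC_x(v,w)$ be the subspace corresponding to $\mC_x(r,s)$. It does not depend on the reordering, since $\mC$ contains all permutations of factors.

These spaces are stable under adjoints and tensor products. They are also stable under composition: a composition is a tensor product followed by contractions, and a contraction is a partial trace up to permutations. They contain the identities, the flips and the canonical solutions of the conjugate equations, all of which correspond to permutation operators. After adjoining direct sums and subobjects, we obtain an even tensor category $\mC_x^\sharp$ with $(\ii) = \bC$.

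The inclusion $\mC_x^\sharp \ra \hilb$ is a point. An automorphism of it is determined by its component $u$ at $H$, since the component at $\bar H$ must be $\bar u$. The unitaries $u$ that occur are exactly those of $\mG_x$. By Lemma \ref{points}(2), $\mC_x(r,s) = (\hrs)_{\mG_x}$. Now (F2) gives $\mC = \wa\mG$.
\end{proof}

Let $\mE' \ra X$ be a second bundle of rank $d$, and $\mG' \subseteq \UE'$ a closed group bundle. An {\em isomorphism} $\wa\mG \ra \wa{\mG'}$ is a family of $C(X)$-linear bijections $(\ers)_\mG \ra (\mE'^r,\mE'^s)_{\mG'}$ that preserves composition, adjoints, tensor products and the flip. As in Lemma \ref{ext}, $P\mE$ is the bundle of unitary frames.

\begin{cor}
\label{isodual}
The duals $\wa\mG$ and $\wa{\mG'}$ are isomorphic if and only if there is a $\ud$-equivariant homeomorphism $\mG \backslash P\mE \simeq \mG' \backslash P\mE'$ over $X$.
\end{cor}

\begin{proof}
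For $t \in (\ers)_\mG$ and $p \in P\mE_x$, put $\tilde t[p] := p^{*\otimes s} t_x p^{\otimes r}$. This identifies $(\ers)_\mG$ with the space of continuous $\ud$-equivariant maps $\mG \backslash P\mE \ra (\hrs)$, and proves sufficiency.

Conversely, let $\Phi$ be an isomorphism. The antisymmetric projection $A \in (\mE^d,\mE^d)$ is a linear combination of permutations, so $\Phi$ preserves it. On each fibre $A = RR^*$, where $R \in H^d$ is an antisymmetric unit vector, and $\langle R,(b \otimes 1_{d-1})R \rangle = d^{-1}{\rm tr}(b)$. Therefore
\begin{equation}
\label{ptr}
(1_s \otimes A)(t \otimes 1_{d-1})(1_r \otimes A) = d^{-1} \Tr(t) \otimes A \ , \qquad t \in (\mE^{r+1},\mE^{s+1}) \ ,
\end{equation}
and $\Phi$ commutes with $\Tr$. In particular it preserves the function ${\rm tr}(t^*t) \in C(X)$, so $\Phi(t)_x$ depends only on $t_x$.

Take $\mC = \wa\mG$ in the previous proof. The map $t_x \mapsto \Phi(t)_x$ respects the operations used to build $\mC_x^\sharp$, so it extends to a second point of that category. By Lemma \ref{points}(1), there is a unitary $u : \mE_x \ra \mE'_x$ with $\Phi(t)_x = u^{\otimes s} t_x u^{*\otimes r}$ for all $t$. It follows that the maps
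\[
[p] \mapsto ( \tilde t[p] )_{t \in \wa\mG} \ , \qquad [p'] \mapsto ( \widetilde{\Phi(t)}[p'] )_{t \in \wa\mG}
\]
have the same image. They are continuous and equivariant, and they are injective by Thm.\ref{galois}. Their domains are compact, so we get the required homeomorphism. It lies over $X$ because $C(X) \subseteq \wa\mG$.
\end{proof}

\begin{rem}
For $\mG = \UE$ the quotient is $X$, and for $\mG = \SUE$ it is the circle bundle of the determinant of $\mE$. These are the two cases treated in \cite[Cor.4.16, Cor.4.18]{Vas05}.
\end{rem}

\subsection{Subalgebras of $\coe$.}

We denote by $\mO_\mG \subseteq \coe$ the closed span of the spaces $(\ers)_\mG$.

\begin{lem}
\label{fix}
For every closed group bundle $\mG$ we have $(\mO_\mG)_x = \mO_{\mG_x}$, $\st(\mO_\mG) = \mG$, and $\mO_\mG = \{ t \in \coe : \mG \subseteq \st(t) \}$.
\end{lem}

\begin{proof}
The first two equalities follow from Thm.\ref{galois}. Averaging over $\mG_x$ shows that $\mO_{\mG_x}$, the closed span of the spaces $(\hrs)_{\mG_x}$, is the whole fixed-point algebra in $\mO_d$. So the third equality follows from (F2).
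\end{proof}

Let $G$ be a group of sections of $\UE$. In \cite{Vas05}, $\wa G$ is the category of $G$-invariant arrows, $\mO_G$ is their closed span, and the spectral bundle is $\st(\mO_G)$. Let $\langle G \rangle$ be the smallest closed group bundle containing all values of elements of $G$.

\begin{cor}
\label{spectral}
The spectral bundle of $G$ is $\langle G \rangle$, and $\wa G = \wa{\langle G \rangle}$. The algebra $\mO_G$ consists of all $G$-invariant elements of $\coe$, and its fibre at $x$ is $\mO_{\langle G \rangle_x}$.
\end{cor}

\begin{proof}
Since $\st(t)$ is a closed group bundle, $t \in \coe$ is $G$-invariant if and only if $\langle G \rangle \subseteq \st(t)$. Apply Lemma \ref{fix}.
\end{proof}

\begin{ex}
Let $x_0$ be a non-isolated point of $X$. Put $\mG_{x_0} := \SUE_{x_0}$, and let the other fibres be trivial. Then $\mG$ is a closed group bundle whose only section is the identity, so it is not a spectral bundle. Hence, whenever $X$ is infinite, some admissible category is not the dual of any group of unitaries of $\mE$.
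\end{ex}

In the next theorem the subalgebra is not assumed to be $\sigma$-stable, or generated by intertwiners, as it is in \cite[Lemma 4.5]{Vas05}. When $X$ is a point, the statement follows from the theorem of Mukohara and Izumi on compact group actions with simple fixed-point algebra and trivial relative commutant (\cite{Muk24}). We give a direct proof, whose first step adapts a device of Cuntz (\cite{Cun77}; compare \cite[\S 3]{DR87}).

\begin{thm}
\label{inter}
The map $\mG \mapsto \mO_\mG$ is an order-reversing bijection from the closed group bundles contained in $\SUE$ onto the set of all \sC algebras $\mF$ with $\mO_\SUE \subseteq \mF \subseteq \coe$.
\end{thm}

\begin{proof}
Injectivity is part of Lemma \ref{fix}. Given $\mF$, we have $\mG := \st(\mF) \subseteq \SUE$ and $\mF \subseteq \mO_\mG$. As $C(X) \subseteq \mF$, by (F2) it suffices to prove $\mF_x = \mO_{\mG_x}$ for each $x$. So we may assume that $X$ is a point and $\mO_\sud \subseteq \mF \subseteq \mO_d$. Invariant unit vectors of $H^N$, such as the antisymmetric vector $R \in H^d$, are then isometries in $\mF$.

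{\em Step 1: $\mF$ is graded.} Fix $M \geq 1$. The $\sud$-module $H^{d-1}$ contains $\bar H$, so there is an invariant unit vector $v \in {\rm Sym}^{2M}H \otimes H^{2M(d-1)}$. We permute the factors of $R \otimes v$ so that two factors of $R$ occupy the places $1$ and $M+2$, and the $2M$ symmetric factors of $v$ occupy the other places up to $2M+2$. Call the resulting vector $w \in \mF$. For $1 \leq j \leq M$, the range of $1_j \otimes w$ is antisymmetric in the places $j+1$ and $j+M+2$, while the range of $w \otimes 1_j$ is symmetric in them. Thus
\begin{equation}
\label{orth}
\sigma^j(w)^* w = 0 \ , \qquad 1 \leq j \leq M \ .
\end{equation}
Let $t \in \mF$, and let $t_l$ be its component of degree $l$ for the circle action. Given $\delta > 0$, choose $t' = \sum_{|n| \leq m} t'_n$ with $\|t-t'\| < \delta$, $t'_n \in (H^r,H^{r+n})$ and $r \geq m > |l|$. With $M = 2m$, equations (\ref{intw}) and (\ref{orth}) give
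\[
\sigma^{r+l}(w)^* \, t' \, \sigma^r(w) = \sum_n \sigma^{r+l}(w)^* \sigma^{r+n}(w) \, t'_n = t'_l \ .
\]
Hence $\sigma^{r+l}(w)^* t \, \sigma^r(w) \in \mF$ is within $2\delta$ of $t_l$, and $t_l \in \mF$. By Fej\'er's theorem, $\mF$ is the closed span of its homogeneous elements.

{\em Step 2: $\mF$ is the closed span of the spaces $\mC(r,s) := \mF \cap (\hrs)$.} For $r \geq |l|$, consider the contractions
\[
E_{r,n}(t) := \sigma^{r+l}(R^n)^* \, t \, \sigma^r(R^n)
\]
on the space of elements of degree $l$. They preserve $\mF$ and, by (\ref{intw}), fix $(H^r,H^{r+l})$ pointwise. If $t \in (H^{r+nd},H^{r+l+nd})$, then $E_{r,n}(t) \in (H^r,H^{r+l})$, and so $E_{r,n'}(t) = E_{r,n}(t)$ for $n' \geq n$. Such elements are dense. Therefore $E_r := \lim_n E_{r,n}$ exists pointwise, and is a contractive projection onto $(H^r,H^{r+l})$ that preserves $\mF$. The ranges increase and have dense union, so $E_r(t) \ra t$ as $r \ra \infty$.

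{\em Step 3: $\mC$ is admissible.} It contains the permutations, and is stable under composition, adjoints and $t \mapsto t \otimes 1$. Hence it is stable under tensor products. As in (\ref{ptr}), $\Tr(t) = d \, \sigma^s(R)^* t \, \sigma^r(R)$ for $t \in (H^{r+1},H^{s+1})$, so it is stable under partial traces. By Thm.\ref{galois} and Step 2, $\mC = \wa\mG$ and $\mF = \mO_\mG$.
\end{proof}

\begin{ex}
Partial traces cannot be omitted from Thm.\ref{galois}, and $\SUE$ cannot be replaced by $\UE$ in Thm.\ref{inter}. Let $\psi_1,\ldots,\psi_d$ be the generators of $\mO_d$, represented on a Hilbert space with a unit vector $\xi$ such that $\psi_1\xi = \xi$. Let $\mF$ consist of the elements that commute with the projection onto $\bC\xi$. Permutations fix $\xi = \psi_1^r\xi$, so $\mO_\ud \subseteq \mF$. Since $\psi_2^*\xi = 0$, we also have $\psi_2\psi_2^*, \psi_2\psi_i\psi_2^* \in \mF$, and the stabilizer of these elements is trivial. Nevertheless $\psi_2 \notin \mF$. The spaces $\mF \cap (\hrs)$ satisfy all conditions of admissibility except the last.
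\end{ex}

\section{Embedding Functors.}
\label{sec_emb}

In this section a {\em category over} $X$ is an even tensor category with $(\ii) = C(X)$. An {\em embedding} of it is a $C(X)$-linear tensor functor into $\vect(X)$. Embeddings are isometric, by Lemma \ref{points} and (F1). Evenness is necessary for their existence, by Lemma \ref{twist}.

\subsection{Embeddings and group bundles.}

The following criterion extends those of \cite[\S 7]{Vas09} and \cite[\S 6]{Vas09A} to arbitrary categories over $X$.

\begin{prop}
\label{emb}
Let $\mT \simeq \vect_K(Y)$, where $K$ is a compact group, $Y$ is compact and $Y/K = X$. The following are equivalent:
\begin{enumerate}
\item $\mT$ has an embedding;
\item $\mT$ is $C(X)$-linearly equivalent to $\rep\mG$, for a compact group bundle $\mG \ra X$;
\item there are a free compact $K$-space $P$ with $P/K = X$ and a continuous equivariant map $P \ra Y$ over $X$.
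\end{enumerate}
They hold if $Y \ra X$ has a section. If they hold and $K$ is finite, then $Y \ra X$ has a local section at every point.
\end{prop}

\begin{proof}
If (2) holds, the forgetful functor is an embedding. Conversely, for an embedding $I$, the space $\mG := \iso(I,I)$ is a compact group bundle acting on every $I\rho$. So it has enough representations, and $I$ lifts to a tensor functor $\mT \ra \rep\mG$. The composition $\mG \ra \pt\rep\mG \ra \pt\mT$ is an equivalence by Lemma \ref{points}(1). Prop.\ref{tannaka} and Prop.\ref{sw} now give (2).

Let $\pi : Y \ra X$ be the orbit map. Given $I$, let $P$ be the space of pairs $(y,u)$, with $y \in Y$ and $u : I_{\pi(y)} \ra \ev_y$ an isomorphism. It is compact by (\ref{defiso}), and $K$ acts by $g(y,u) := (gy,g \circ u)$. By Prop.\ref{tannaka}, each fibre of $P \ra X$ is a single free orbit, which proves (3). Given $P$ as in (3), the homomorphism $K \ltimes P \ra X$ is a weak equivalence. By Cor.\ref{weak} we get an embedding $\vect_K(Y) \ra \vect_K(P) \simeq \vect(X)$.

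Pullback along a section of $\pi$ is an embedding. If $K$ is finite, then $P \ra X$ is a covering, and its local sections give local sections of $\pi$.
\end{proof}

\begin{ex}
\label{sqrt}
For $f \in C(X)$, let $\bZ_2$ act on $Y_f := \{ (x,z) \in X \times \bC : z^2 = f(x) \}$ by $z \mapsto -z$. If $\vect_{\bZ_2}(Y_f)$ has an embedding, then $f$ has a continuous square root near every point. The coordinate function of the closed disc thus gives a category with no embedding over any neighbourhood of the centre.
\end{ex}

\subsection{Uniqueness.}

\begin{thm}
\label{unique}
For a compact space $X$ the following are equivalent:
\begin{enumerate}
\item every category over $X$ has exactly one embedding, up to isomorphism;
\item every category over $X$ has at most one embedding, up to isomorphism;
\item $X$ is extremally disconnected.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (3). The map $Y \ra X$ of Thm.\ref{duality} has a section, so an embedding exists. For two embeddings $I,I'$, the map $\iso(I,I') \ra X$ is surjective by Lemma \ref{points}(1). It therefore has a section, which is an isomorphism $I \ra I'$. This proves (1), and (1) implies (2).

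Assume (2), and let $U \subseteq X$ be open. Let $Y$ be the compact $\bZ_2$-space obtained from $X \times \{\pm 1\}$ by identifying $(x,1)$ with $(x,-1)$ for $x \in \partial U$. One section of $Y \ra X$ is $s(x) := [x,1]$. Another section $s'$ equals $[x,1]$ on $\overline U$ and $[x,-1]$ on $X - U$. Since $s^* \simeq s'^*$, Thm.\ref{duality}(3) gives a continuous map $g : X \ra \{\pm 1\}$ with $s' = gs$. Then $g = 1$ on $U$, hence on $\overline U$, and $g = -1$ outside $\overline U$. So $\overline U$ is open.
\end{proof}

\subsection{Existence.}

\begin{defn}
A compact space $X$ is {\bf thin} if every $x \in X$ has arbitrarily small open neighbourhoods $U$ such that $\partial U$ is finite and $U - \{x\}$ contains no circle.
\end{defn}

Zero-dimensional spaces, finite graphs and the Hawaiian earring are thin. The closed $\sin(1/x)$-curve is not, nor is any metrizable space of dimension greater than one. The next lemma is a local variant of Countryman's analysis of the spaces on which all functions have square roots (\cite{Cou67}).

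\begin{lem}
\label{thin}
Let $X$ be a compact metric space. If every $f \in C(X)$ has a continuous square root near every point, then $X$ is thin.
\end{lem}

\begin{proof}
{\em Step 1: each $x$ has a neighbourhood $U$ with no circle in $U - \{x\}$.} Otherwise there are disjoint circles $S_n \not\ni x$ converging to $x$. Let $f$ map $S_n$ homeomorphically onto $\{|z| = 1/n\}$, put $f(x) := 0$, and extend $f$ by the Tietze theorem. It has no square root near $x$.

{\em Step 2: $X$ has no convergence continuum.} Suppose that $C = \lim_n C_n$ is one. Passing to a subsequence, we may assume the $C_n$ pairwise disjoint. Fix $a \in C$ and put $h := {\rm dist}(\cdot,a)$. Let $g(t) := t\sin(1/t)$, $g(0) := 0$, and choose
\[
0 < \alpha_j < \beta_j < \max\nolimits_C h \ , \qquad \beta_j \ra 0 \ , \qquad g(\alpha_j)g(\beta_j) < 0 \ .
\]
For fixed $j$ and large $n$, $h(C_n)$ contains $[\alpha_j,\beta_j]$. Then some component $D_{n,j}$ of $C_n \cap h^{-1}[\alpha_j,\beta_j]$ contains points $a_{n,j}$, $b_{n,j}$ at which $h$ takes the values $\alpha_j$, $\beta_j$; otherwise (C1) would disconnect $C_n$. After passing to a diagonal subsequence and renumbering, $a_{n,j}$ and $b_{n,j}$ converge as $n \ra \infty$, for every $j$.

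Put $q_n := g \circ h + i/n$ for even $n$, and $q_n := |g \circ h| + i/n$ for odd $n$. The function equal to $q_n^2$ on $C_n$ and to $(g \circ h)^2$ on $C$ is continuous on the closed set $C \cup \bigcup_n C_n$. Extend it to $X$, and let $\phi$ be a square root near $a$. Choose $j$ so that $\phi$ is defined on $\{h \leq \beta_j\}$. As $q_n$ has no zeros, $\phi/q_n$ is a constant sign on $D_{n,j}$. Hence
\[
\phi(a_{n,j}) \phi(b_{n,j}) = q_n(a_{n,j}) q_n(b_{n,j}) \ .
\]
The left side converges. The right side has opposite nonzero limits along even and odd $n$, a contradiction.

{\em Step 3: if $A \subseteq X$ is closed and contains no circle, and $a \neq b$ lie in $A$, then $a$ has an open neighbourhood in $A$ with finite boundary in $A$, whose closure misses $b$.} By (C1), we may assume that $a,b$ lie in the same component $D$ of $A$. By Step 2, (C2) and (C3), there is $c \in D$ such that $D - \{c\}$ is the disjoint union of relatively open sets $D_a \ni a$ and $D_b \ni b$.

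For each $\delta > 0$, only finitely many components of $A$ have diameter greater than $\delta$. Indeed, a Hausdorff limit of distinct such components would lie in a single component, and so be a convergence continuum. By (C1), there are clopen subsets $A = N_0 \supseteq N_1 \supseteq \cdots$ with intersection $D$. The components of $N_n - N_{n+1}$ have diameters at most $\delta_n$, where $\delta_n \ra 0$. By (C1) again, $N_n - N_{n+1}$ has a finite partition into clopen sets of diameter less than $\delta_n + 2^{-n}$. Thus $A - D$ is a disjoint union of nonempty clopen sets $W_m$, of which only finitely many have diameter greater than any given $\delta > 0$.

Let $\pi : A \ra D$ be the identity on $D$, and send each $W_m$ to a point of $D - \{c\}$ at distance less than $2\,{\rm dist}(W_m,D)$ from $W_m$. Then $\pi$ is continuous and $\pi^{-1}(c) = \{c\}$. The set $\pi^{-1}(D_a)$ is the required neighbourhood.

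{\em Step 4.} Fix $x$ and put $h := {\rm dist}(\cdot,x)$. For small $r > 0$, the set $A := h^{-1}[r,2r]$ contains no circle, by Step 1. Taking finite intersections and unions of the sets of Step 3, we find by compactness a relatively open $V \subseteq A$ with finite boundary in $A$, such that $h^{-1}(r) \subseteq V$ and $\overline V \cap h^{-1}(2r) = \emptyset$. Then $\{h < r\} \cup V$ is an open neighbourhood of $x$ with finite boundary, contained in $\{h < 2r\}$.
\end{proof}

For an interval and a Lie group, the next lemma is the path lifting theorem of Montgomery and Yang (\cite[II.6]{Bre72}), from which we borrow the induction on the group.

\begin{lem}
\label{section}
Let $X$ be a thin compact metric space, $K$ a product of unitary groups, and $Y$ a compact $K$-space with $Y/K = X$. Then $Y \ra X$ has a section.
\end{lem}

\begin{proof}
In the first two steps, $L$ is a compact Lie group and $S$ is a locally compact Hausdorff $L$-space whose orbit space is an open set $V \subseteq X$.

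{\em Step 1: if $S \ra V$ has local sections, and $L$ is connected or $V$ contains no circle, then it has a section.} Choose a countable, locally finite cover of $V$ by open sets $V_n$ with finite boundary, such that each $\overline V_n$ lies in the domain of a local section $s_n$. The compact sets $D_n := \overline V_n - \bigcup_{m<n} V_m$ form a locally finite cover of $V$, and $D_m \cap D_n \subseteq \partial V_m$ for $m < n$. Let $B$ be the set of points that lie in more than one $D_n$. Each $B \cap D_n$ is finite. It suffices to modify the sections $s_n|_{D_n}$ so that they agree on $B$.

Suppose that $L$ is connected, and fix a point $y_b$ over each $b \in B$. Using paths in $L$ and bump functions with disjoint supports, we find continuous maps $g_n : D_n \ra L$ with $g_n(b)s_n(b) = y_b$ for $b \in B \cap D_n$. The sections $g_n s_n$ agree on $B$.

Suppose instead that $V$ contains no circle. By (C1), after splitting each $D_n$ into finitely many relatively clopen pieces, we may assume that $B \cap D_n$ lies in one component of $D_n$. By (C4), any two of its points are joined by an arc in $D_n$. Consider the bipartite graph whose vertices are the pieces $D_n$ and the points $b \in B$, with an edge when $b \in D_n$. A cycle would give two points of $B$ joined both by an arc in one piece and by an arc in a finite union of other pieces. These arcs meet in a finite set, so their union would contain a circle. Hence the graph is a forest. Choose a piece as the root of each tree and proceed outwards. Every new piece $D_n$ is reached through a single point $b$, and we multiply $s_n$ by a constant element of $L$ to match the value already fixed at $b$.

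{\em Step 2: if $V$ contains no circle, then $S \ra V$ has a section.} By induction on the dimension and the number of components, we may assume the claim for all proper closed subgroups of $L$. Let $V^L \subseteq V$ be the closed set of orbits of fixed points. If $y$ is not fixed, the inductive hypothesis applies to the $L_y$-space $S_y$, and gives a local section near the orbit of $y$. By Step 1, there is a section over $V - V^L$. We extend it by the unique points over $V^L$. The extension is continuous, because a fixed point has a base of invariant neighbourhoods.

{\em Step 3: the lemma holds for $K = \ud$.} Let $y \in Y$ lie over $x$. We shrink a slice $S_y$ so that its orbit space $U$ has no circle in $U - \{x\}$. Step 2 gives a section of $S_y - \{y\} \ra U - \{x\}$. Since $y$ is fixed by $L_y$, this section extends continuously by $x \mapsto y$. So local sections exist, and Step 1 applies to the connected group $\ud$.

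{\em Step 4.} Let $K = \prod_{i \in \Lambda} \bU(d_i)$. For $J \subseteq \Lambda$, put $Y_J := Y / \prod_{i \notin J} \bU(d_i)$; thus $Y_\emptyset = X$ and $Y_\Lambda = Y$. Consider the pairs $(J,s)$, with $s$ a section of $Y_J \ra X$, ordered by inclusion and lifting. For a chain $\{J_\alpha\}$ with union $J$, compactness shows that $Y_J \ra \varprojlim Y_{J_\alpha}$ is bijective, hence a homeomorphism. So Zorn's lemma gives a maximal pair $(J,s)$. If $i \notin J$, the inverse image of $s(X)$ in $Y_{J \cup \{i\}}$ is a compact $\bU(d_i)$-space with orbit space $s(X) \simeq X$. By Step 3, $s$ lifts, against maximality. Hence $J = \Lambda$.
\end{proof}

\begin{thm}
\label{exist}
For a compact metrizable space $X$ the following are equivalent:
\begin{enumerate}
\item every category over $X$ has an embedding, and so is the representation category of a compact group bundle over $X$;
\item every $f \in C(X)$ has a continuous square root near every point;
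\item $X$ is thin.
\end{enumerate}
\end{thm}

\begin{proof}
Ex.\ref{sqrt} shows that (1) implies (2), and Lemma \ref{thin} that (2) implies (3). If (3) holds, we present the category as $\vect_K(Y)$ by Thm.\ref{duality}, and apply Lemma \ref{section} and Prop.\ref{emb}.
\end{proof}

\begin{ex}
\label{nonmet}
Metrizability cannot be dropped. Give $B := \{\pm 1\}^\bN$ the discrete topology, and let $X := \bN^+ \times B^+$ be the product of the one-point compactifications. This space is zero-dimensional, hence thin. Every $f \in C(X)$ has a square root, since $\{f \neq 0\}$ is a countable disjoint union of clopen sets on which a root exists.

Glue the trivial double coverings of $\bN \times B^+$ and $\bN^+ \times B$ by the function $(n,b) \mapsto b(n)$. The one-point compactification $Y$ of the result is a $\bZ_2$-space with orbit space $X$. A local section at $(\infty,\infty)$ would give a factorization $b(n) = c_1(n,b) c_2(n,b)$ into signs, for $n$ and $b$ outside finite sets, with $c_1(n,\cdot)$ and $c_2(\cdot,b)$ continuous at $\infty$. Then all but countably many $b$ would agree eventually with $\pm c_1(\cdot,\infty)$. This is impossible, as $B$ is uncountable. By Prop.\ref{emb}, $\vect_{\bZ_2}(Y)$ has no embedding.
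\end{ex}

\end{document}
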